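# The crepant resolution conjecture for hard Lefschetz orbifolds and the orbifold GW/DT correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bryan–Graber crepant resolution conjecture, in all genera and all curve classes, for every projective hard Lefschetz orbifold with a projective crepant resolution. The dimension is arbitrary, and no torus action or semisimplicity is assumed. We deduce the Gromov–Witten/Donaldson–Thomas correspondence for all projective hard Lefschetz Calabi–Yau 3-orbifolds.

## 1. Introduction

### 1.1 Results

An *orbifold* is a connected smooth Deligne–Mumford stack over $\mathbb C$ with trivial generic stabilizer. It is *hard Lefschetz* if its stabilizers act on tangent spaces with determinant one and $\operatorname{age}(g)=\operatorname{age}(g^{-1})$ for every stabilizer element $g$. Gromov–Witten invariants are those of [AGV], and curve classes are numerical.

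Let $\mathcal X$ be a hard Lefschetz orbifold with projective coarse space $X$. Let $\pi:Y\to X$ be a projective crepant resolution with prime exceptional divisors $E_1,\dots,E_r$. Put $\mathfrak E=\bigoplus\mathbb ZE_i$ and $\mathbb T=\mathfrak E\otimes\mathbb C^*$. A curve class $\beta$ on $Y$ defines a character $q^\beta$ of $\mathbb T$. For a curve class $b$ on $X$ and a twisted class $x\in H^2_{CR}(\mathcal X)$, put
$$
\langle\vec\alpha\rangle^Y_{g,b}(q)=\sum_{\pi_*\beta=b}\langle\alpha_1,\dots,\alpha_n\rangle^Y_{g,\beta}\,q^\beta,\qquad
\langle\vec\alpha\rangle^{\mathcal X}_{g,b}(x)=\sum_{k\ge0}\frac1{k!}\langle\alpha_1,\dots,\alpha_n,x^{\otimes k}\rangle^{\mathcal X}_{g,b}.
$$
A $\pi$-ample basis of $\mathfrak E$ gives coordinates on $\mathbb T$ in which the first series is a Laurent series at the large radius limit $q=0$.

**Theorem 1.** *There exist a torsion point $c\in\mathbb T$, a path from $q=0$ to $c$, and a graded $H^*(X)$-linear isometry $L:H^*(Y)\to H^*_{CR}(\mathcal X)$ with $L1=1$, such that the following holds for all $2g-2+n>0$, all $b$ and all $\vec\alpha$. The series $\langle\vec\alpha\rangle^Y_{g,b}$ converges near $q=0$. It continues analytically along the path to a function holomorphic at $c$, and*
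$$
\langle\vec\alpha\rangle^Y_{g,b}(c\,e^{\ell})=\langle L\vec\alpha\rangle^{\mathcal X}_{g,b}(L\ell)\qquad\text{for }\ell\in\mathfrak E_{\mathbb C}\text{ near }0. \tag{1}
$$

*Along a component of $\operatorname{Sing}X$ with generic transversal slice $\mathbb C^2/\mathbb Z_h$, the substitution $e^t=c\,e^{L^{-1}x}$ is as follows. Write $t=\sum t_jC_j$ on the slice, where $C_1,\dots,C_{h-1}$ is the exceptional chain and $t_0=t_h=0$. Let $x_k$ be the coefficient of the twisted sector corresponding to $C_k$, and put $\xi=e^{\pi i/h}$. Then*
$$
t_j-t_{j-1}=\frac{\pi i(2j-1-h)}h-\frac1h\sum_{k=1}^{h-1}\xi^{(1-2j)k}x_k. \tag{2}
$$

This is the conjecture of Bryan and Graber [BG], including its higher genus form. The case $g=b=0$, $n=3$ is Ruan's cohomological crepant resolution conjecture for these orbifolds. For $b\ne0$, the divisor equation removes the condition $2g-2+n>0$. The theorem applies, for example, to $\operatorname{Hilb}^m(S)\to\operatorname{Sym}^m(S)$ for every smooth projective surface $S$.

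Now suppose that $\dim\mathcal X=3$, $K_{\mathcal X}\cong\mathcal O$ and $H^1(\mathcal O_{\mathcal X})=0$. Let $Y$ be the Bridgeland–King–Reid resolution. The McKay equivalence identifies the multi-regular classes on $\mathcal X$ with the pairs $(\beta,m)$ consisting of a curve class and an Euler characteristic on $Y$. Give such a class the weight $p^mq^\beta Q^{\pi_*\beta}$. By [BCR], the coefficient of $Q^b$ in the reduced multi-regular DT series of $\mathcal X$ is the expansion of a rational function $DT'_b(p,q)$. Put
$$
\sum_b GW'_b(u,x)\,Q^b=\exp\sum_{b\neq0,\ g\ge 0}\langle\ \rangle^{\mathcal X}_{g,b}(x)\,u^{2g-2}Q^b .
$$

**Theorem 2.** *For every $b$,*
$$GW'_b(u,x)=DT'_b\big(-e^{iu},\,c\,e^{L^{-1}x}\big).$$
*Here the right side is expanded in $u$, and its coefficients are holomorphic at $x=0$.*

Formula (2) makes this explicit whenever the generic stabilizers of the singular curves are cyclic. This allows arbitrary points $[\mathbb C^3/G]$ with $G\subset SO(3)$. Up to complex conjugation and labelling conventions, it is the substitution of [RZ, Ro]. Along components of type $D$ or $E$, and in degrees other than two, we prove that $L$ exists but do not compute it.

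### 1.2 Previous work

Ross and Zong [RZ] proved the GW/DT correspondence, proposed in [BCY], for local $\mathbb Z_h$-gerbes over $\mathbb P^1$. They asked whether it extends to noncyclic orbifolds. Ross [Ro] proved both it and the crepant resolution conjecture for toric Calabi–Yau 3-orbifolds with transverse $A$-singularities.

The other main known cases of the crepant resolution conjecture are these.

- **Toric targets:** toric orbifolds and suitable complete intersections in genus zero [CIJ], and compact weak Fano toric orbifolds in all genera [CI].
- **Local quotients:** $[\mathbb C^2/G]$ in type $A$ [CCIT1, Zh] and type $D$ [Hu, BM], the cohomological statement in all ADE types [LP], and some polyhedral quotients in genus zero [BGh, Hu].
- **Hilbert schemes:** $\operatorname{Hilb}^m(\mathbb C^2)$ in all genera [PT], and $\operatorname{Hilb}^m(S)$ for projective $S$ in the exceptional classes $b=0$ [Ne].

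Theorem 2 also uses the DT crepant resolution theorem [BCR] and Pardon's proof of the MNOP conjecture [Pa].

### 1.3 Method

We realize $Y$ and $\mathcal X$ as the source and sink of a $\mathbb C^*$-action on a projective orbifold $W$, which is generically $X\times\mathbb P^1$. Their Gromov–Witten theories are two summands of the equivariant theory of $W$. These summands are exchanged by the Galois involution of the quantum cohomology of the generic fibre $\mathbb P^1$. We construct $W$ so that it is Fano over the codimension two points of $X$. This forces the generating series to satisfy algebraic differential equations, and turns the Galois symmetry into analytic continuation.

Several ideas are borrowed. The localization formalism is Givental's [Gi, CGT]. Polynomiality on a master space is exploited in [CGL]. Master spaces, shift operators and spectral summands are used for birational comparisons in genus zero in [I2, KKPY]. The role of hard Lefschetz was found in [CIT], and the type $A$ calculation follows [CCIT1].

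## 2. Master spaces

Fix an ample Cartier class $A$ on $X$. We use the same letter for its pullbacks.

**Lemma 3.** *The map $\pi$ is semismall, and $A$ satisfies the hard Lefschetz theorem on $H^*(Y)$ and on $H^*_{CR}(\mathcal X)$.*

*Proof.* By the motivic McKay correspondence [DL], $\dim\pi^{-1}(x)$ is the largest age of an element of the stabilizer of $x$. The age of $g$ is half the codimension of its fixed locus, so $\pi$ is semismall. Hard Lefschetz on $Y$ is then the theorem of [dCM]. On $\mathcal X$ it holds sector by sector, because the cohomologies of all sectors are centred in the same degree. ∎

In particular each $E_i$ maps onto a subvariety of codimension two. Remove a closed set of codimension at least three from $X$ to obtain $X^\circ$ with the following property: at its singular points, $X^\circ$ and its resolution are étale locally the product of a smooth variety with a *slice* $\mathbb C^2/G$ and its minimal resolution.

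**Definition.** A *master space* is a projective orbifold $W$ with a $\mathbb C^*$-action, an invariant morphism $W\to X$, and an ample $\mathbb Q$-class $H$, such that:

1. Over $X^{sm}$, $W$ is $X^{sm}\times\mathbb P^1$. We write $f$ for the class of the fibre.
2. The closures $F_+$ and $F_-$ of $X^{sm}\times0$ and $X^{sm}\times\infty$ are disjoint smooth fixed divisors whose normal bundles are pulled back from their coarse spaces. We write their equivariant Chern classes as $\pm\lambda+\rho_\pm$.
3. $F_-=\mathcal X$, and $F_+$ is a Gorenstein orbifold, crepant over $X$. The class $A$ satisfies hard Lefschetz on $H_\pm:=H^*_{CR}(F_\pm)$.
4. The class $\Theta:=H+K_W$ is nonzero and $\Theta\cdot f=0$.

**Proposition 4.** *There is a master space with $F_+=Y$ such that $\Theta$ vanishes on every curve in a fibre over $X^\circ$. Over $X^\circ$ it is étale locally the product of a smooth variety with a 3-orbifold $W_G$ that is Fano over $\mathbb C^2/G$.*

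*Proof.* **A singular model.** Since $X$ is $\mathbb Q$-factorial, there is $D_0=\sum m_iE_i$ with $-D_0$ $\pi$-ample. Replace $D_0$ by a multiple, so that $\mathcal J=\pi_*\mathcal O(-D_0)$ satisfies $\mathcal J^k=\pi_*\mathcal O(-kD_0)$ and vanishes to order at least $6$ along the stacky locus of $\mathcal X^\circ$.

Let $s$ be the coordinate on $\mathbb P^1$, and let $W_0$ be the blowup of $X\times\mathbb P^1$ in $(\mathcal J,s)$. It is covered by $X\times(\mathbb P^1\setminus0)$, the total space of $\mathcal O_Y(-D_0)$, and $\operatorname{Spec}\mathcal O_X[s,\mathcal J/s]$. The complement of the first two charts is $Z=\{s=\mathcal J/s=0\}$. The divisor $\mathcal L=F_++F_-$ is ample over $X$, and $Z$ is the common zero locus of its sections $s$ and $\mathcal J/s$.

**Over $X^\circ$.** For each component of $\operatorname{Sing}X$ define a valuation by $\nu(\sum a_js^j)=\min(\operatorname{ord}a_j+3j)$, where ord is the order of vanishing along that component on $\mathcal X$. On a slice, $\nu$ comes from a positive grading of $\mathcal O[s,\mathcal J/s]$, and $\nu\ge3$ on $s$ and on $\mathcal J/s$.

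Let $V^\circ$ be the resulting weighted blowup of $W_0|_{X^\circ}$ along $Z$, with exceptional divisor $E$. It has quotient singularities because $W_0\setminus Z$ does. In slice coordinates $(z_1,z_2)$, the form $dz_1\,dz_2\,ds/s$ has divisor $E-F_+-F_-$. Hence $-K_{V^\circ}\equiv\mathcal L-E$ over $X^\circ$.

The sections $s$ and $\mathcal J/s$ show that $\mathcal L-3E$ is nonnegative on every contracted curve not contained in $E$. It is positive on the contracted curves in $E$. Since $\mathcal L-\epsilon E$ is relatively ample for small $\epsilon>0$, so are $\mathcal L-E$ and $\mathcal L-2E$.

**Extension over $X$.** For sufficiently divisible $k$, let $V$ be the normalized blowup of the base ideal of those sections of $k\mathcal L$, locally over $X$, that have $\nu\ge2k$. This ideal is cosupported in $Z$, and $V$ restricts to $V^\circ$. If $2k\bar E$ is the exceptional Cartier divisor, then $\mathcal L-2\bar E$ is relatively nef. So $\mathcal L-\bar E$ is relatively ample.

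It remains to resolve $V$ equivariantly without changing the canonical orbifold over $V'=V^\circ\cup(W_0\setminus Z)$; compare [LT, Theorem 3]. That orbifold is $[P/GL_N]$, where its frame bundle $P$ is affine over $V'$. Choose a coherent $\mathbb C^*\times GL_N$-subsheaf of the pushforward of $\mathcal O_P$ to $V$ that generates this algebra over $V'$. Multiply it by a high power of the ideal of $V\setminus V'$. By finite generation of invariants, the $\mathcal O_V$-algebra $\mathcal B$ it then generates has $\mathcal B^{GL_N}=\mathcal O_V$.

Thus $[\operatorname{Spec}\mathcal B/GL_N]$ has good moduli space $V$ and is properly stable over $V'$. Apply the canonical Kirwan reduction of stabilizers [ER], and then functorial resolution. Both are equivariant, and both induce blowups of the moduli space with centres disjoint from $V'$. The result is a projective orbifold $W$.

For $H$, take the pullback of $\mathcal L-\bar E$, minus a small divisor lying over $V\setminus V'$, plus a large multiple of $A$. ∎

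## 3. Localization

Let $W$ be any master space.

### 3.1 Notation

Let $\mathsf N\subset N_1(W)_{\mathbb Q}$ be a lattice containing all curve classes. We enlarge it by finite index when needed. Fix a very general real ample class $H'$. Let $\Lambda$ be the field of series $\sum_{\beta\in\mathsf N} c_\beta Q^\beta$, with $c_\beta\in\mathbb C((\lambda^{-1/2}))$, that have finitely many terms with $H'\cdot\beta$ below any given bound. A series is *small* if all its terms have $H'\cdot\beta>0$.

Let $Q_a$ be the monomials of a basis of $\mathsf N$, and $D_a$ the dual divisor classes. Put $\mathbb F=\Lambda(\log\lambda,\log Q_a)$. This is a differential field with constants $\mathbb C$. Its derivations are $\partial_\lambda$ and the $\partial_D$, where $\partial_DQ^\beta=(D\cdot\beta)Q^\beta$.

Lift every divisor class $D$ to have weight $0$ on $F_+$. Its weight on $F_-$ is then $-(D\cdot f)\lambda$. Write $Q^{D/z}=\prod Q_a^{D_a/z}$. In generating series we weight the class $\beta$ by $Q^\beta y^{A\cdot\beta}$, with $y$ a new formal variable. Setting $y=0$ retains only curves in fibres over $X$.

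"Degree" means half the Chen–Ruan degree, with $\deg\lambda=\deg z=1$ and $\deg Q^\beta=c_1(W)\cdot\beta$. Let $\mathcal R\subset\Lambda$ be the ring of finite sums of homogeneous series $\sum_{j\ge0,\beta}c_{j,\beta}\lambda^jQ^\beta$ that have, for each ample class, finitely many terms below any given bound. Fix a homogeneous $\mathbb C[\lambda]$-basis of the equivariant Chen–Ruan cohomology $H_W$. Since $W$ is proper, its generating series have coefficients in $\mathcal R$.

We allow a bulk class $\tau_W$, inserted any number of times in all invariants of $W$. It is a finite linear combination of terms $Q^\beta1_v$ of degree one, where $\beta\neq0$ is in the relative Mori cone and $1_v$ is the fundamental class of a twisted sector. It will be chosen in §6.

For any Gromov–Witten theory at a parameter $\tau$, define $S(z)$ by
$$(S(z)a,b)=(a,b)+\Big\langle\!\!\Big\langle \frac a{z-\psi},b\Big\rangle\!\!\Big\rangle_{0}.$$
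We use the following standard facts [Gi, CG, Ts]. We have $S^*(-z)=S(z)^{-1}$ and $J=zS^*1$. The tangent spaces of Givental's cone are the spaces $S_\tau^{-1}H[[z]]$. Finally,
$$
(z+z')\Big\langle\!\!\Big\langle \frac a{z-\psi},\frac b{z'-\psi}\Big\rangle\!\!\Big\rangle_0=(S(z)a,S(z')b)-(a,b). \tag{3}
$$
For $W$ we have $z\partial_DS_W+S_WD=\mathcal A_DS_W$, where $\mathcal A_D=(D+\partial_D\tau_W)\star$.

A *theory* $\Omega$ is a collection of ancestor correlators $\Omega_{g,n}$ with $2g-2+n>0$. We need two operations on theories [Gi; PPZ, §2].

- The translate $\Omega[v]$ is obtained by inserting any number of copies of $z(1-v(z))$. For a Gromov–Witten theory and a scalar $a$, the dilaton equation gives $\Omega[av]_{g,n}=a^{2-2g-n}\Omega[v]_{g,n}$. We use this as the definition when the scalar part of $v$ is not close to $1$.
- Let $R(z)$ be an invertible power series with $R^*(-z)R(z)=1$; we call it an *isometry*. Then $R*\Omega$ is the finite sum over stable graphs with $\Omega$ at the vertices, $R^{-1}$ at the legs, and $\big(\eta^{-1}-(R^{-1}(z)\otimes R^{-1}(z'))\eta^{-1}\big)/(z+z')$ at the edges. Here $\eta$ denotes the relevant pairing.

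One has $(R_1R_2)*\Omega=R_1*(R_2*\Omega)$ and $(R*\Omega[R^{-1}1])[v]=R*\Omega[R^{-1}v]$.

Let $\Delta$ be the Stirling series
$$
\log\Delta(x)=\frac{x-x\log x}z+\frac12\log x-\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}\Big(\frac zx\Big)^{2k-1}.
$$
It satisfies $\Delta(x+z)=\Delta(x)/x$. Regard $H_\pm$ as a summand of the localized $H_W$. Expanding each $Q$-coefficient of $S_W$ at $z=0$, put
$$\Psi_\pm=S_W\,\Delta(\pm\lambda+\rho_\pm)\,Q^{D/z}\big|_{H_\pm}.$$

### 3.2 The two summands

**Proposition 5.** *There are a theory $\Omega_0$ on a space $H_0$, even classes $\boldsymbol\tau_\pm\in H_\pm\otimes\mathbb F[[y]]$, and a homogeneous isometry $R(z):H_+\oplus H_-\oplus H_0\to H_W$ over $\Lambda[[y]]$, with the following properties.*

(a) *$\Omega_W=R*(\Omega_+[v_+]\oplus\Omega_-[v_-]\oplus\Omega_0)$. Here $\Omega_\pm$ is the ancestor theory of $F_\pm$ at $\boldsymbol\tau_\pm$, and $v_\pm$ are the components of $R^{-1}1$.*

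(b) *$\Psi_\pm=R\,S_{F_\pm}(\boldsymbol\tau_\pm)$.*

(c) *$R$ transforms $z\partial_D-\mathcal A_D$ into a block diagonal operator, with one block for each fixed component. At $z=y=0$, the eigenvalues of $\mathcal A_D$ on a block differ by small terms from the weight of $D$ on that component.*

*The Novikov variables of $F_\pm$ are absorbed into $\boldsymbol\tau_\pm$, whose $H^2$-part is $\sum D_a|_{F_\pm}\log Q_a-\rho_\pm\log(\pm\lambda)$ plus small terms.*

*Proof.* **The graph sum.** Localization identifies $H_W$ with the state space of the fixed locus, twisted by the inverse Euler class of its normal bundle. We write "tw" for this twisted theory.

A component of a fixed stable map either maps into the fixed locus, or covers an orbit closure and has special points only at its two ends. Call a maximal connected union of components of the first kind a *vertex*. A node joining a vertex to the rest of the curve has a smoothing parameter of nonzero weight. It therefore persists in fixed deformations, and the normalization sequence splits the obstruction theory there.

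In the virtual localization formula [GP], a vertex thus contributes a twisted virtual class. Each adjacent node contributes the inverse twisted pairing times $1/(-\psi-\psi')$. We never evaluate the remaining factors, so the orbits need not be isolated.

Remove the vertices that are not contracted by the stabilization map to $\overline M_{g,n}$. What remains consists of genus zero trees: unmarked tails, legs carrying one marking, and bridges. Summing their contributions gives power series $\varepsilon(z)$, $l(z)$ and $e(z,z')$ in the cotangent classes at the attaching points. They do not depend on $g$ or $n$, and $\varepsilon$, $l-1$, $e$ are small.

Let $S^{-1}H_W[[z]]$, with $S=S_\tau^{tw}$, be the tangent space of the twisted cone at the point with coordinate $\varepsilon$. The Kontsevich–Manin comparison [CG, Appendix 2] replaces a descendant insertion $a(z)$ at $\tau$ by the ancestor insertion $[Sa]_+$. So $\Omega_W$ is a stable graph sum in $\Omega^{tw}_\tau$ with
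$$\text{translation }[S(\varepsilon-\tau)]_+,\qquad\text{legs }P=[Sl]_+,\qquad\text{edges }V=[(S\otimes S)e]_{++}.$$

**Genus zero identities.** Apply the same decomposition to genus zero descendant invariants. Separate the cases according to whether a descendant marking lies on a vertex. One obtains
$$
(S_W(z)a,b)=(a,l(-z)b)+\Big\langle\!\!\Big\langle\frac a{z-\psi},\,l(\psi)b\Big\rangle\!\!\Big\rangle^{tw}_{0,\varepsilon}.
$$
This says that $S_W^{-1}b$ is the tangent vector with nonnegative part $lb$. Hence $S_W^{-1}=S^{-1}P$, and $P$ is an isometry.

In the same way, $J_W(-z)=-zS_W^{-1}1$ is the point of the twisted cone with coordinate $\varepsilon$. Apply $S$ and use $[S(\tau-z)]_+=-z$. This gives $[S(\varepsilon-\tau)]_+=z(1-P1)$.

Finally, the two-point function in (3) for $W$ equals that of the twisted theory plus $(S(z)a\otimes S(z')b,\,V(-z,-z'))$. The first term accounts for both markings lying on one vertex. Applying (3) to both theories gives
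$$V=\big(\eta^{-1}-(P(z)\otimes P(z'))\eta^{-1}\big)/(z+z').$$
Therefore $\Omega_W=P^{-1}*\Omega^{tw}_\tau[P1]$ and $S_W=P^{-1}S$. Since $S$ is block diagonal, $P^{-1}$ has property (c).

**Removing the twist.** Stabilizers act trivially on the normal bundles of $F_\pm$. By quantum Riemann–Roch [CG, Ts], the twisted descendant potential of $F_\pm$ is obtained from the untwisted one by quantizing $\Delta(\pm\lambda+\rho_\pm)$. The factor $(\pm\lambda)^{-\rho_\pm/z}$ acts by rescaling the Novikov variables. The scalar exponential acts by the string equation, and the scalar square root by the dilaton equation. The remaining factor is $1+O(\lambda^{-1})$.

Let $\boldsymbol\tau_\pm$ be the parameter whose tangent space $\Delta$ carries to the twisted tangent space at $\tau$. Then $R'=S^{tw}_\tau\,\Delta\,S_{F_\pm}(\boldsymbol\tau_\pm)^{-1}$ is a power series in $z$. The ancestor–descendant formula, applied to both theories, gives $\Omega_\tau^{tw}=R'*\Omega_\pm[R'^{-1}1]$ on this block.

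Take $R=P^{-1}R'$, with $R'=1$ on the other blocks. Every step is homogeneous. ∎

**Lemma 6.** *There is a matrix $\mathbb S$ over $\mathcal R[[z,y]]$ with $\mathbb S\,e^{z\partial_\lambda}\Psi_\pm=\Psi_\pm$ for both signs.*

*Proof.* This is the shift operator, as in [I1, §3]. Consider the Seidel bundle $(W\times(\mathbb C^2\setminus0))/\mathbb C^*\to\mathbb P^1$. Its fibres over $0$ and $\infty$ have equivariant parameters $\lambda$ and $\lambda+z$. The class $\tau_W$ extends to it, being a combination of fundamental classes of sectors.

Let $\mathbb S$ be the matrix of genus zero invariants in section classes, with one insertion from each of these two fibres. Measure degrees from the section through $F_+$. The entries lie in $\mathcal R[[z,y]]$ by properness.

A fixed map consists of a section through a fixed point of $W$ together with trees in the two fibres. Summing over the trees gives
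$$\mathbb S=S_W(\lambda,z)\,\mathcal S\,S_W(\lambda+z,z)^{-1},$$
where $\mathcal S$ is the block diagonal contribution of the sections.

On $F_\pm$, the directions tangent to $F_\pm$ contribute the Poincaré pairing, as they do for a trivial action. The normal direction is a line bundle of degree $\mp1$ on the section, with no orbifold twist. Its cohomology is zero for $F_+$, and has weights $\rho_--\lambda$ and $\rho_--\lambda-z$ for $F_-$. Relative to the twisted pairing,
$$\mathcal S_+=\lambda+\rho_+,\qquad \mathcal S_-=Q^f/(\rho_--\lambda-z).$$
The claim follows from $\Delta(x+z)=\Delta(x)/x$, since $Q^{D/z}|_{F_-}$ contains the factor $(Q^f)^{-\lambda/z}$. ∎

Let $u_\pm$ and $\mathbf t_\pm$ be the $H^0$- and $H^2$-components of $\boldsymbol\tau_\pm|_{y=0}$. Put $\mathbf t_X=\sum D_a|_{F_-}\log Q_a\in H^2(X)\otimes\mathbb F$, using nonequivariant restrictions.

**Lemma 7.** *Let $j_0$ and $j_2$ be the $H^0$- and $H^2$-components of $z^{-1}Q^{D/z}\Delta(\pm\lambda+\rho_\pm+z)\,J_W|_{F_\pm,\,y=0}$. Then $j_0$ is $e^{u_\pm/z}$ times an invertible power series in $z$, and*
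$$\mathbf t_\pm=\operatorname{Res}_{z=0}\,j_2/j_0. \tag{4}$$
*Moreover, $\mathbf t_\pm-\mathbf t_X$ is a combination of exceptional divisors and twisted classes.*

*Proof.* Take adjoints in Proposition 5(b) and apply them to $1$. The expression in the lemma becomes $S_{F_\pm}^*(\boldsymbol\tau_\pm)\,v_\pm(-z)$. By crepancy, at $y=0$ the operator $e^{-u_\pm/z}S_{F_\pm}^*-1$ strictly raises the degree. Writing $v^0,v^2$ for the components of $v_\pm(-z)$, we get
$$j_0=e^{u_\pm/z}v^0,\qquad j_2=e^{u_\pm/z}(\mathbf t_\pm v^0/z+v^2).$$
This gives (4).

The series $J_W|_{y=0}$ is defined by proper pushforward from spaces of maps to fibres. So it commutes with étale base change on $X$. Over $X^{sm}$ it is the $J$-function of $\mathbb P^1$, and hence $\mathbf t_\pm-\mathbf t_X$ vanishes there. ∎

From now on assume that $\mathbf t_+$ has no twisted component. This is automatic when $F_+=Y$. In general, define $\mathfrak E$, $\mathbb T$ and $\langle\vec\alpha\rangle^{F_+}_{g,b}(q)$ using the exceptional Cartier divisors on the coarse space of $F_+$. Then
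$$\mathbf t_+=\mathbf t_X+\log\mathbf q,\qquad \mathbf t_-=\mathbf t_X+\mathbf x,$$
where $\mathbf q\in\mathbb T(\Lambda)$ and $\mathbf x$ is small and twisted. Both involve only classes contracted over $X$.

## 4. Galois conjugation

Put $\delta=\lambda\sqrt{1+4Q^f/\lambda^2}\in\Lambda$, and define
$$
k_0=\mathbb C(\lambda)(Q^\beta:\Theta\cdot\beta=0),\qquad K_0=\operatorname{Frac}\mathcal R,\qquad k=k_0(\delta),\qquad K=K_0(\delta).
$$

**Lemma 8.** *Let $k'\subset\mathbb F$ be a finite extension of $k_0$. Then $K_0$ and $k'$ are linearly disjoint over $k_0$, and every element of $K_0k'$ killed by $\partial_\Theta$ lies in $k'$.*

*Proof.* Let $\zeta=Q^\gamma$, where $\Theta\cdot\gamma$ is the positive generator of $\Theta(\mathsf N)$. If $\lambda^jQ^\beta$ has degree $e$ and $j\ge0$, then
$$\Theta\cdot\beta=H\cdot\beta+j-e\ge H\cdot\beta-e.$$
So an element of $\mathcal R$ has finitely many terms with $\Theta\cdot\beta$ below any given bound. This gives an embedding $K_0\subset k_0((\zeta))$. Hence $K_0\otimes_{k_0}k'\subset k'((\zeta))$ is a field, on which $\partial_\Theta$ acts as a nonzero multiple of $\zeta\partial_\zeta$. ∎

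In particular, $\delta\mapsto-\delta$ defines an automorphism $\sigma_0$ of $K$ over $K_0$.

A *conjugation* is a differential embedding $\sigma:\mathbb F\to\mathbb U$ over $K_0$, where $\mathbb U$ is any differential field containing $\mathbb F$. Its *sign* $\epsilon$ is defined by $\sigma\delta=\epsilon\delta$. We write $\mathcal C$ for the constants of $\mathbb U$, and let $\sigma$ act coefficientwise on series in $z$ and $y$. It need not be continuous in $Q$, so we apply it only to finite algebraic expressions in elements of $\mathbb F$.

We use two standard facts [Ko].

- **(D1)** Let $K'$ be a differential field between $K_0$ and $\mathbb F$. Every differential embedding $K'\to\mathbb F$ over $K_0$ extends to a conjugation. An element fixed by all conjugations fixing $K'$ lies in $K'$. (Take for $\mathbb U$ the residue fields at minimal primes of the reduced differential ring $\mathbb F\otimes_{K'}\mathbb F$.)
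- **(D2)** If $K'\subset K''$ are fields stable under a family of derivations, then $K'$ and the constants of $K''$ are linearly disjoint over the constants of $K'$.

**Proposition 9.** *For every conjugation $\sigma$ of sign $\epsilon$, there is a graded $H^*(X)$-linear isometry $L:H_+\otimes\mathcal C\to H_\epsilon\otimes\mathcal C$ with $L1=1$, such that $L\sigma(\mathbf t_+)-\mathbf t_\epsilon$ is constant and*
$$
\sigma\big(\langle\vec\alpha\rangle^{F_+}_{g,b}(\mathbf q)\big)=
\begin{cases}\langle L\vec\alpha\rangle^{F_+}_{g,b}(\mathbf q)&\text{if }\epsilon=+,\\ \langle L\vec\alpha\rangle^{\mathcal X}_{g,b}(\mathbf x)&\text{if }\epsilon=-.\end{cases} \tag{5}
$$

*Proof.* **Step 1: $\sigma$ carries the $+$ summand to the $\epsilon$ summand.** Let $\mathcal A=\mathcal A_H|_{y=0}$. By Proposition 5(b), it acts on the $\pm$ block as quantum multiplication by $\partial_H\boldsymbol\tau_\pm$ on $F_\pm$. At $y=0$ this product is graded, by crepancy. So $\mathcal A$ has a single eigenvalue $e_\pm$ on that block.

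The weights of the ample class $H$ at the source and at the sink are strictly extreme. By Proposition 5(c), $e_\pm$ occurs in no other block.

Restriction to a general fibre intertwines $\mathcal A$ with quantum multiplication by $(H\cdot f)\mathsf h$ on $\mathbb P^1$, where $\mathsf h(\mathsf h+\lambda)=Q^f$. Comparing leading terms gives
$$e_\pm=(H\cdot f)(-\lambda\pm\delta)/2.$$

Let $\Pi_\pm=R\,\mathrm{pr}_\pm R^{-1}$. The idempotents $\sigma\Pi_+$ and $\Pi_\epsilon$ both commute with $z\partial_H-\mathcal A_H$. At $z=y=0$, both equal the spectral projector of $e_\epsilon$. The lowest order term in $(z,y)$ of $(1-\Pi_\epsilon)\,\sigma\Pi_+$ would therefore commute with $\mathcal A$ and map one generalized eigenspace into the others. So this product is zero.

It follows that the isometry $R^{-1}\sigma(R)$ restricts to an isometry $G(z):H_+\to H_\epsilon$ and matches the orthogonal complements. Since $\sigma$ fixes $\Omega_W$, Proposition 5(a) gives
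$$\Omega_\epsilon[v_\epsilon]=G*\sigma(\Omega_+[v_+]),\qquad v_\epsilon=G\,\sigma v_+. \tag{6}$$

**Step 2: the connection matrix is constant.** Put $S_\pm=S_{F_\pm}(\boldsymbol\tau_\pm-u_\pm)$. The number $c_1(F_\pm)\cdot\beta$ is bounded when $A\cdot\beta$ is. So, by the dimension axiom, $S_\pm$ has entries in $\mathbb F[z^{-1}][[y]]$. Put
$$\Phi_\pm=RS_\pm=e^{-u_\pm/z}\Psi_\pm,\qquad U=S_\epsilon^{-1}\,G\,\sigma(S_+).$$
Then $\sigma\Phi_+=\Phi_\epsilon U$, and $U$ has entries in $\mathbb U((z))[[y]]$.

The equation $z\partial_D\Psi_\pm=\mathcal A_D\Psi_\pm$ gives $z\partial_DU=aU$, with $a=\partial_D(u_\epsilon-\sigma u_+)\in\mathbb U$. The lowest power of $z$ at $y=0$ shows that $a=0$. Thus $\partial_DU=0$. The operator $\partial_A-d$ acts locally nilpotently on the coefficient of $y^d$, so $U$ is independent of $y$. At $y=0$ the maps $\Phi_\pm$ are $H^*(X)$-linear, and hence so is $U$.

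Lemma 6 reads $\mathbb S\,c_\pm e^{z\partial_\lambda}\Phi_\pm=\Phi_\pm$, where
$$c_\pm=c_\pm^0\exp\sum_{j\ge1}\frac{z^j\,\partial_\lambda^j\log c_\pm^0}{(j+1)!},\qquad c^0_\pm=e^{\partial_\lambda u_\pm}\in\Lambda^\times.$$
Hence $(\sigma c_+/c_\epsilon)\,e^{z\partial_\lambda}U=U$. The lowest power of $z$ gives $\sigma c^0_+=c^0_\epsilon$, and so $\sigma c_+=c_\epsilon$. Therefore $\partial_\lambda U=0$, and $U$ has entries in $\mathcal C((z))$.

**Step 3: hard Lefschetz.** Let $\mu$ be the grading operator, centred at zero, and let $\mathcal E=z\partial_z+\lambda\partial_\lambda+\partial_{c_1(W)}$. Homogeneity and adjunction give
$$(\mathcal E+\mu)\Phi_\pm=\Phi_\pm\big(\mu+c_1(F_\pm)/z\big).$$
The classes $c_1(F_\pm)$ come from the same class on $X$, so $U$ intertwines them. Thus $z\partial_zU+[\mu,U]=0$. In other words $U=\sum U_jz^{-j}$, where $U_j$ raises the degree by $j$.

Each $U_j$ commutes with $A$, so it is a highest weight vector in the $\mathfrak{sl}_2$-module $\operatorname{Hom}(H_+,H_\epsilon)$. Hence $U_j=0$ for $j<0$.

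The power series $G=S_\epsilon U\sigma(S_+)^{-1}$ now has no positive powers of $z$. So $G=U_0$ is a constant graded isometry. Pairing $1$ with the top power of $A$ shows $U_01=\pm1$. Let $L=\pm U_0$ be normalized by $L1=1$. Apply $U\sigma(S_+)^{-1}=S_\epsilon^{-1}U_0$ to $1$ and compare coefficients of $z^{-1}$. This gives
$$L\sigma(\boldsymbol\tau_+-u_+)-(\boldsymbol\tau_\epsilon-u_\epsilon)\in H^2_{CR}(F_\epsilon)\otimes\mathcal C. \tag{7}$$

**Step 4: removing the translations.** Remove the scalar factor of $v_\pm$ by the dilaton equation. Then every term of $z(1-v_\pm)$ is divisible by $y$, or has total degree greater than one in $z$ and cohomology. At each order in $y$, the dimension axiom allows only finitely many such insertions.

So the translations in (6) commute with $\sigma$ and can be undone. We obtain $\Omega_\epsilon=L*\sigma\Omega_+$; the possible sign cancels because $\Omega[-v]_{g,n}=(-1)^n\Omega[v]_{g,n}$.

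Stable correlators do not depend on $u_\pm$. By (7), the classes $\boldsymbol\tau_\pm-u_\pm-\mathbf t_\pm$ correspond under $L\sigma$. Their terms are divisible by $y$ or have degree greater than one, so they too can be removed from the primary correlators by finite Taylor expansions. Thus the primary correlators at $\mathbf t_+$ and $\mathbf t_\epsilon$ correspond.

Finally, separate the classes $b$ by their eigenvalues under $\partial_D$ for $D\in N^1(X)$, and divide by $e^{\mathbf t_X\cdot b}\in K_0$. This is (5). ∎

## 5. From conjugation to analytic continuation

**Lemma 10.** *Let $\mathsf W$ be a square matrix over $\mathbb C[[q]][q^{-1}]$ with nonzero determinant. If the entries of all $(\partial_{q_j}\mathsf W)\mathsf W^{-1}$ are algebraic over $\mathbb C(q)$, then $\mathsf W$ converges.*

*Proof.* Algebraic elements of $\operatorname{Frac}\mathbb C[[q]]$ are meromorphic germs. So on a general line through $0$, $\mathsf W$ is a formal Laurent fundamental solution of a meromorphic differential equation. Such an equation has a regular singularity, and its formal solutions converge. A formal series that converges along an open set of directions converges, by Baire's theorem applied to its homogeneous parts. ∎

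**Proposition 11.** *Suppose that $\mathbf q$ is algebraic over $k$. Suppose also that $\sigma_0|_k$ extends to $\sigma_1:k(\mathbf q)\to\Lambda$ with $\sigma_1\mathbf q=c\,e^{\boldsymbol\ell}$, where $c\in\mathbb T(\mathbb C)$ is torsion and $\boldsymbol\ell$ is small. Then the first paragraph of Theorem 1 holds with $F_+$ in place of $Y$, and $\mathbf x=L\boldsymbol\ell$.*

*Proof.* Choose the relatively ample basis of $\mathfrak E$ so that its cone contains $H'|_{F_+}$, modulo $N^1(X)$, in its interior. Then the coordinates $\mathbf q_j$ are small. Their leading terms show that their differentials are independent. So substituting $\mathbf q$ embeds $\operatorname{Frac}\mathbb C[[q]]$ in $\mathbb F$. Likewise, substituting $\boldsymbol\ell$ embeds $\operatorname{Frac}\mathbb C[[\ell]]$.

By Lemma 8, $\sigma_1$ extends to $K(\mathbf q)$ over $K_0$. For any conjugation extending it, Proposition 9 gives $d\mathbf x=L\,d\boldsymbol\ell$. Hence $L|_{\mathfrak E}$ is defined over $\mathbb C$, is independent of the conjugation, and satisfies $\mathbf x=L\boldsymbol\ell$.

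In the $k(\mathbf q)$-span of our derivations, choose $\theta_j$ with $\theta_j\mathbf q_i=\delta_{ij}\mathbf q_i$, and let $\Xi$ be the annihilator of $\mathbf q$. Since $\mathbf q$ is algebraic over $k_0$, we have $\partial_\Theta\in\Xi$. By Lemma 8, the $\Xi$-constants of $K(\mathbf q)$ lie in the function field $k(\mathbf q)$. They therefore form a *finite* extension $k_1$ of $\mathbb C(\mathbf q)$.

**Differential equations.** Fix $g,n,b$. Take a basis of the $\mathbb C$-span of the series $\langle\vec\alpha\rangle^{F_+}_{g,b}$. Let $\mathsf W_+$ be an invertible Wronskian matrix of this basis, formed using monomials in the $\theta_j$, with the basis itself as first row.

By (5), a conjugation fixing $K(\mathbf q)$ multiplies $\mathsf W_+$ on the right by a constant matrix. So $M_j=(\theta_j\mathsf W_+)\mathsf W_+^{-1}$ has entries in $K(\mathbf q)$, by (D1). These entries are $\Xi$-constants, so they lie in $k_1$.

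Form $\mathsf W_-$ from the series $\langle\vec\alpha\rangle^{\mathcal X}_{g,b}(L\ell)$, using the same monomials in the $\partial_{\ell_j}$. Apply (5) to a conjugation extending $\sigma_1$. It gives $\partial_{\ell_j}\mathsf W_-=\sigma_1(M_j)\mathsf W_-$, with $\mathsf W_-$ invertible. Lemma 10, applied at $q=0$ and at $q=c$, shows that both $\mathsf W_+$ and $\mathsf W_-$ converge.

**The path.** Let $\mathcal K_+$ be generated over $k_1$ by the entries of all the $\mathsf W_+$. Let $\mathcal K_-$ be generated over $\sigma_1k_1$ by the entries of all the $\mathsf W_-$. Each is a finite extension of a field of meromorphic germs. Realize them as fields of germs along very general rays approaching $0$ and $c$.

The field $k_1$ is the function field of an irreducible branched cover of $\mathbb T$, and the two realizations select two of its sheets. Choose a path joining these sheets. We may assume that its interior avoids the branch locus and the countably many polar hypersurfaces of the $M_j$. Continuation along it carries each $\mathsf W_+$ to $\mathsf W_-$ times a constant matrix. It therefore defines an isomorphism $\kappa:\mathcal K_+\to\mathcal K_-$ extending $\sigma_1|_{k_1}$.

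**Continuation is a conjugation.** By (D2) applied to $\Xi$, the fields $K(\mathbf q)$ and $\mathcal K_+$ are linearly disjoint over $k_1$. The same holds for $\sigma_1K(\mathbf q)$ and $\mathcal K_-$ over $\sigma_1k_1$. So $\sigma_1$ and $\kappa$ together define an embedding $K(\mathbf q)\mathcal K_+\to\mathbb F$, which is differential by the chain rule.

Extend it to a conjugation and apply Proposition 9. We obtain (1), simultaneously for all $g,n,b$, with $L$ defined over $\mathcal C$. By (D2), all the conditions on $L$ are polynomial equations with coefficients in $\mathbb C$. They have a solution over $\mathcal C$, and hence over $\mathbb C$ by the Nullstellensatz. ∎

## 6. Proof of Theorem 1

We verify the hypotheses of Proposition 11 for the master space of Proposition 4. By (4) and locality, the restrictions of $\mathbf q$ and $\mathbf x$ to a slice are computed on $W_G$. The curve classes of $W_G$ map into $\Theta^\perp\subset\mathsf N$.

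Put $w_\pm=(\lambda\pm\delta)/2$. Then $\sigma_0$ exchanges $w_+$ and $w_-$, and
$$w_+w_-=-Q^f,\qquad\lambda=w_\pm-Q^f/w_\pm.$$

### 6.1 Type A

For $G=\mathbb Z_h$ the orbifold $W_G$ is toric. With $m_0=m_h=0$, its rays are
$$b_i=(i,1,m_i)\ \ (0\le i\le h),\qquad b_*=(h,2,3),\qquad b_\pm=(0,0,\pm1).$$
The $k$-th twisted sector of $F_-$ is the box element $(k,1,0)$. A curve class is a relation $\sum d_jb_j=0$. In particular,
$$\sum_{i=0}^hd_i=-2d_*,\qquad d_--d_+=m(d):=\sum m_id_i+3d_*.$$
Write $Q^d=(Q^f)^{d_-}c_*^{d_*}\prod_{0<i<h}c_i^{d_i}$, and put $a_i^\pm=c_iw_\pm^{m_i}$, with $a^\pm_0=a^\pm_h=1$.

By the mirror theorem for semiprojective toric stacks [CCIT2], the series
$$
I=z\sum_dQ^d\prod_j\frac{\prod_{e\le0,\ e\equiv d_j}(D_j+ez)}{\prod_{e\le d_j,\ e\equiv d_j}(D_j+ez)}\;1_{\sum\lceil d_j\rceil b_j}
$$
lies on Givental's cone after $z\mapsto-z$. Here the $D_j$ are the toric divisors, and congruences are modulo $\mathbb Z$.

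The term of class $d$ has order $z^{1-\sum\lceil d_j\rceil-\#\{j:\,d_j\in\mathbb Z_{<0}\}}$ at $z=\infty$. Since $W_G$ is relatively Fano, $\sum d_j>0$ for $d\neq0$. So $I=z+\tau_G+O(1/z)$, where $\tau_G$ is a finite combination of terms $Q^d1_v$ with $v\neq0$. Hence $I=J(\tau_G)$.

Transition maps between slices deform to their linear parts. Monodromy therefore acts on sectors and curve classes either trivially or by the symmetry $i\leftrightarrow h-i$ of the fan, and this preserves $I$. So the classes $\tau_G$ extend to a global bulk class $\tau_W$. We use this bulk class, taking it to be zero on slices of type $D$ or $E$.

To evaluate (4), put
$$B(x)=\sum_{e\ge0}\frac{Q^{ef}\Delta(x+(e+1)z)}{e!\,z^e},\qquad\text{so that}\qquad xB(x)=B(x-z)-Q^fB(x+z).$$

**On $F_+$.** Only integral $d$ with $d_*,d_-\ge0$ contribute. Summing over $d_-$ produces the factor $B(\lambda+\rho_+-m(d)z)$. Unless $d_0=\dots=d_h=d_*=0$, some $d_i$ is negative. Hence $j_0=B(\lambda)$.

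By Lemma 7, $B(\lambda-z)/B(\lambda)$ is a power series in $z$. By the recursion, its constant term is $w_+$. So the terms with $d_0=\dots=d_h=d_*=0$ contribute
$$\sum C_i\log c_i-\rho_+\log w_+=\sum C_i\log a_i^+$$
to the residue.

Any other term contributing to $j_2$ has exactly one negative $d_i$, and carries the power $z^{d_*-1}$. So only $d_*=0$ contributes to the residue. Writing $\log\mathbf q=\sum t_iC_i$, we get
$$
t_i=\log a^+_i+\sum_{d_i<0,\ d_j\ge0\ (j\ne i)}\frac{(-1)^{-d_i-1}(-d_i-1)!}{\prod_{j\ne i}d_j!}\,(a^+)^d,
$$
where the sum is over $(d_0,\dots,d_h)$ with $\sum d_j=\sum jd_j=0$. This is the constant term in $T$ of $\log\sum_ja_j^+T^{j-i}$, expanded with $a_i^+$ dominant. By factoring the polynomial, we conclude that
$$
\sum_{j=0}^ha_jT^j=\prod_{j=1}^h\big(1+e^{t_j-t_{j-1}}T\big) \tag{8}
$$
holds with $a=a^+$ and $e^t=\mathbf q$.

**On $F_-$.** Now $d_1,\dots,d_{h-1},d_*,d_+$ are nonnegative integers. Summing over $d_+$ and dividing by $j_0$ produces $Q^{m(d)f}B(-\lambda+m(d)z)/B(-\lambda)$, whose constant term is $w_-^{m(d)}$. A twisted term again carries $z^{d_*-1}$. So, with $d_*=0$,
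$$
\mathbf x_k=\sum_{\sum_{0<i<h} id_i\equiv k\ (h)}\frac{(a^-)^d}{d_1!\cdots d_{h-1}!}\,\frac{\Gamma(k/h)\Gamma(1-k/h)}{\Gamma(1+d_0)\Gamma(1+d_h)}.
$$
Let $T_0^h=-1$. By Lagrange inversion and the reflection formula for $\Gamma$, the root $T$ of $\sum a_j^-T^j$ near $T_0$ satisfies
$$
\log\frac T{T_0}=\frac1h\sum_{d\ne0}\frac{(a^-)^d\,T_0^{-hd_h}}{d_1!\cdots d_{h-1}!}\,\frac{\Gamma(-d_h)}{\Gamma(1+d_0)}=\frac1h\sum_kT_0^k\,\mathbf x_k.
$$
Taking $T_0=\xi^{1-2j}$ shows that (8) also holds with $a=a^-$ and with $t$ given by (2) at $x=\mathbf x$.

**Ordering the roots.** Let $\mathbb T_A$ be the factor of $\mathbb T$ belonging to the type $A$ components. Equation (8) defines a finite surjection $\mathbb T_A\to\mathbb C^{\dim\mathbb T_A}$, with one coordinate $a_i$ for each prime divisor. If monodromy exchanges $C_i$ and $C_{h-i}$, then $t_i=t_{h-i}$ and $a_i=a_{h-i}$, and (2) respects this symmetry. In particular, the component $\mathbf q_A$ of $\mathbf q$ is algebraic over $k$.

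The field $k$ is the function field of a torus, with coordinates $w_+$ and the $Q^\beta$. The $a_i^+$ are independent characters of this torus. So the algebraic closure of $\mathbb C(a^+)$ in $k$ corresponds to a connected étale cover of the locus where all $a_i\neq0$.

The pullback of $\mathbb T_A$ to this cover is smooth. It has only one point over each lift of the point $a_i=\binom hi$, and every component must pass through that point. So the pullback is irreducible, and $k\otimes_{\mathbb C(a^+)}\mathbb C(\mathbb T_A)$ is a field.

Consequently $\sigma_0$ extends to $k(\mathbf q_A)$ in such a way that $\sigma_1\mathbf q_A$ is the point (2) at $x=\mathbf x$. By Proposition 11, **Theorem 1 holds when all slices have type $A$.**

### 6.2 Types D and E

We obtain the necessary information about $W_G$ from a test surface.

**The test surface.** Let $G$ have rank $m$, and fix a smooth plane cubic. For $E_m$, blow up $m$ infinitely near points along the cubic at a flex. For $D_m$, do so at a general point, and also blow up the third intersection point of the tangent line there.

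The tangent line and the exceptional $(-2)$-curves form the required configuration on a rational surface $\bar Y$, and they span a primitive sublattice. Contract them to obtain a projective surface $\bar X$, with associated orbifold $\bar{\mathcal X}$.

Moving the points to very general position on the cubic deforms $\bar Y$ to a surface $Y'$ without $(-2)$-curves, on which $A$ is ample. Deformation invariance has two consequences.

- Each $\langle\vec\alpha\rangle^{\bar Y}_{g,b}$ is a Laurent polynomial, because $Y'$ has finitely many effective classes of given $A$-degree.
- There is a series $P(q)=\langle pt,\dots,pt\rangle^{\bar Y}_{g,b}(q)$ in which the terms with exponent of square $-2$ are exactly $\sum_\alpha q^\alpha$, summed over the roots.

For the second, take $b=NA$ with $N\gg0$. For every root $\alpha$, the class $NA+\alpha$ is very ample on $Y'$ and has no higher cohomology. Its arithmetic genus $g$ and the dimension of its linear system are independent of $\alpha$. A unique curve of the system passes through that many general points. It is smooth and unobstructed, so the invariant is $1$.

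**A two-step comparison.** Put $\bar G=G/\{\pm1\}$. Let $\mathcal X_1$ be obtained from $\bar{\mathcal X}$ by replacing $[\mathbb C^2/G]$ with $[T^*\mathbb P^1/\bar G]$. It has only type $A$ points, and its minimal resolution is $\bar Y$. So Theorem 1 holds for $(\mathcal X_1,\bar Y)$.

The construction of $W_{\{\pm1\}}$ is $SL_2$-equivariant. Take $m_1$ sufficiently divisible, and glue $[W_{\{\pm1\}}/\bar G]$ to $\bar X^{sm}\times\mathbb P^1$. This is a master space from $\mathcal X_1$ to $\bar{\mathcal X}$ that is Fano over $\bar X$, so $\Theta$ can be taken to be a multiple of $A$. Give it the bulk class $\tau_{\{\pm1\}}$.

A $\bar G$-cover of a genus zero curve with at most one branch point is trivial. So the $J$-function of this slice is that of $W_{\{\pm1\}}$. By §6.1 with $h=2$, the class $\mathbf t_+$ is untwisted and Proposition 11 applies.

All the sums involved are finite, so the two comparisons compose. Using the divisor equation, we obtain a map $\varphi(x)=c'e^{L'x}$, with $c'$ torsion and $L'$ an isometry, such that
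$$\langle pt,\dots,pt\rangle^{\bar{\mathcal X}}_{g,b}(x)=P(\varphi(x)). \tag{9}$$

**Rigidity.** Now take the master space of Proposition 4 from $\bar Y$ to $\bar{\mathcal X}$, with slice $W_G$. Let $\sigma$ be a conjugation. Put $\mathbf q'=\mathbf q$ if its sign is $+$, and $\mathbf q'=\varphi(\mathbf x)$ otherwise. By Proposition 9 and (9),
$$P(\sigma\mathbf q)=P(\mathbf q'),$$
and $d\log\mathbf q'$ is obtained from $d\log\sigma\mathbf q$ by a constant isometry.

All monomials on both sides are eigenvectors of the derivations dual to $\log\sigma\mathbf q$. Compare the terms whose eigenvalue has square $-2$. This shows that the sets $\{\sigma\mathbf q^\alpha\}$ and $\{\mathbf q'^\alpha\}$, indexed by the roots, coincide. By (D1) and Lemma 8,
$$
\prod_\alpha(T-\mathbf q^\alpha)\in k[T],\qquad \sigma_0\prod_\alpha(T-\mathbf q^\alpha)=\prod_\alpha\big(T-\varphi(\mathbf x)^\alpha\big). \tag{10}
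$$
These coefficients are killed by $\partial_D$ for $D\in N^1(\bar X)$. So they involve only the curve classes of $W_G$, and (10) is a statement about the slice.

**Return to $X$.** Monodromy may identify some curve classes of $W_G$, and we check that (10) survives this specialization. For corresponding coefficients $\chi_\pm$ of the two products, (10) says
$$B_1(Q,w_\pm)\,\chi_\pm=B_2(Q,w_\pm)$$
for Laurent polynomials $B_1\ne0$ and $B_2$. The identified classes are separated by the derivations $\partial_D$ with $D\cdot f=0$, and these fix $w_\pm$. Apply a shortest product of such derivations that gives $B_1$ a nonzero specialization. By the Leibniz rule, we obtain identities of the same form after specialization.

Thus (10) holds in the Novikov field of $W$, for each component of type $D$ or $E$. The roots generate a subgroup of finite index in the character lattice of the corresponding factor of $\mathbb T$. So $\mathbf q$ is algebraic over $k$.

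Extend the embedding $\sigma_1$ of §6.1 arbitrarily to $k(\mathbf q)$. By (10), each $\sigma_1\mathbf q^\alpha$ is a root of unity times the exponential of a small series. The same is then true of the coordinates of $\sigma_1\mathbf q$. Proposition 11 completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

Let $PT(Y)$ be the stable pairs series of $Y$, and let $PT_{exc}(Y)$ be its part with $\pi_*\beta=0$. Let $Z_b(p,q)$ be the coefficient of $Q^b$ in $PT(Y)/PT_{exc}(Y)$. We use two known results.

- By [BS] and the main theorem of [BCR], $Z_b$ is a Laurent expansion of the rational function $DT'_b$.
- By [Pa], each $q$-coefficient of $Z_b$ is a rational function of $p$, and substituting $p=-e^{iu}$ gives
$$Z_b^{GW}(u,q):=[Q^b]\exp\sum_{b'\ne0,\ g\ge0}\langle\ \rangle^Y_{g,b'}(q)\,u^{2g-2}Q^{b'}.$$

Write $DT'_b=P_1/P_2$ with $P_1,P_2$ Laurent polynomials. Then $P_2Z_b=P_1$, so
$$P_2(-e^{iu},q)\,Z^{GW}_b=P_1(-e^{iu},q).$$
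The powers of $u$ in $Z_b^{GW}$ are bounded below by $-2A\cdot b$. Hence $Z^{GW}_b$ is the $u$-expansion of $DT'_b(-e^{iu},q)$, and its coefficients are rational functions of $q$.

Each coefficient is also a polynomial in finitely many series $\langle\ \rangle^Y_{g,b'}$. By Theorem 1 it is holomorphic at $c$, and at $q=c\,e^{L^{-1}x}$ it equals the same polynomial in the series $\langle\ \rangle^{\mathcal X}_{g,b'}(x)$. This is the corresponding coefficient of $GW'_b$. ∎
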